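# Continuity and transience of all side-swapping $\mathrm{SLE}_\kappa(\rho)$ processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The process $\mathrm{SLE}_\kappa^\beta(\rho)$ is the variant of $\mathrm{SLE}_\kappa(\rho)$ whose force point chooses its side afresh at each excursion, with bias $\beta$. Miller and Sheffield used light cones of the Gaussian free field (GFF) to treat the one-sided case $\beta=\pm1$ in the light cone regime. They left open the continuity for $\kappa\le4$ and $|\beta|<1$. We prove that $\mathrm{SLE}_\kappa^\beta(\rho)$ is generated by a continuous, transient curve for every choice of parameters for which it is defined, including $\rho=-2$. In the range $\rho<\frac\kappa2-2$ where side-swapping occurs, the curve is Hölder continuous in capacity time if and only if $\kappa\ne8$ and $\rho\neq\frac\kappa2-4$, and its law is continuous in the parameters. One argument, based on the reverse Loewner flow and the free boundary GFF, covers this entire range. In particular it gives a direct proof that the $\mathrm{SLE}_8$ curve exists.

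## 1 Introduction

An $\mathrm{SLE}_\kappa(\rho)$ process [LSW03] is a chordal Loewner chain in the upper half-plane $\mathbf H$ whose driving function $W$ interacts with a force point $V$. The distance $|W-V|$ is $\sqrt\kappa$ times a Bessel process of dimension
$$\delta=1+\frac{2(\rho+2)}{\kappa}.$$
If $\delta\ge2$, the two points do not meet after time $0$, and the chain is known to be a continuous, transient curve [MS16]. If $\delta\le0$, the process is not defined. Our subject is the remaining range $\delta\in(0,2)$, that is,
$$\kappa>0,\qquad -2-\tfrac\kappa2<\rho<\tfrac\kappa2-2. \tag{1.1}$$

In this range Sheffield [She09] constructed a family of scale-invariant processes by making each excursion of $W-V$ positive with probability $(1+\beta)/2$, independently of the others. For $\rho\ne-2$, every $\beta\in[-1,1]$ is allowed. For $\rho=-2$ one must take $\beta=0$, but one may add a local time drift $\mu\in\mathbf R$. We call these parameter choices *admissible* and write $\mathrm{SLE}_\kappa^\beta(\rho)$, suppressing $\mu$. The definition is recalled in Section 2.1.

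The existence of a curve has been proved one regime at a time. For $\rho=0$ the process is ordinary $\mathrm{SLE}_\kappa$, which was treated in [RS05] for $\kappa\ne8$ and in [LSW04] for $\kappa=8$. The other results that we know of are the following; see also the recent review in [KKMT26].

| $\kappa$ | $\rho$, subject to (1.1) | Asymmetry | Reference |
|---|---|---|---|
| any | $\rho>-2$ | $\beta=\pm1$ | [MS16, Theorem 1.3] |
| $(0,4)$ | $\frac\kappa2-4\le\rho<-2$ | $\beta=\pm1$ | [MS19, Theorem 1.1] |
| $(2,4)$ | $\rho<\frac\kappa2-4$ | any $\beta$ | [MSW17, Theorem 10.3] |
| $(4,\infty)$ | $\rho\ne-2$ | any $\beta$ | [MSW17, Theorem 10.2] |
| $4$ | $\rho=-2$ | any $\mu$ | [MSW17, Proposition 5.3] |

These proofs identify the path with a geometric object: a flow line, an ordered light cone, or a trunk carrying loops. For $\kappa\le4$, $\rho>\frac\kappa2-4$ and $|\beta|<1$, Miller and Sheffield had no such interpretation, and they posed continuity as an open problem [MS19, footnote 2]. Our first theorem solves this problem and covers all the other cases missing from the table.

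**Theorem 1.1.** *For all admissible parameters, $\mathrm{SLE}_\kappa^\beta(\rho)$ is almost surely generated by a continuous curve $\eta:[0,\infty)\to\overline{\mathbf H}$, and $|\eta(t)|\to\infty$ as $t\to\infty$.*

By Carathéodory's theorem, the process in a Jordan domain is therefore a continuous path which converges to its target.

The proof does not use the existence of any SLE curve. The case $(\kappa,\rho)=(8,0)$ thus gives the $\mathrm{SLE}_8$ curve without the uniform spanning tree of [LSW04], and without the imaginary geometry and space-filling SLE used by Ambrosio and Miller [AM22].

Ordinary $\mathrm{SLE}_\kappa$ is Hölder continuous in capacity time exactly when $\kappa\ne8$ [JVL11, AL14, KMS21]. With a force point there is a second exceptional line. Call $(\kappa,\rho)$ *critical* if $\kappa=8$ or $\rho=\frac\kappa2-4$.

**Theorem 1.2.** *Fix admissible parameters and parameterize $\eta$ by capacity. There is a deterministic $c>0$ such that the following hold almost surely, for every $T>0$.*

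1. *If $(\kappa,\rho)$ is not critical, then $\eta$ is $c$-Hölder on $[0,T]$.*
2. *If $(\kappa,\rho)$ is critical, then $\eta$ is not Hölder of any order on $[0,T]$, but $|\eta(t)-\eta(s)|=O\big((\log\frac1{|t-s|})^{-c}\big)$ there as $|t-s|\to0$.*

The logarithmic bound holds locally uniformly in the parameters, also across the critical lines. This leads to our last result.

**Theorem 1.3.** *Equip capacity-parameterized curves with the topology of locally uniform convergence. The law of $\eta$ is continuous in $(\kappa,\rho,\beta)$ on the admissible set with $\rho\ne-2$, and in $(\kappa,\mu)$ when $\rho=-2$. More generally, suppose that a sequence of admissible processes and an admissible limit satisfy $(\kappa_k,\rho_k)\to(\kappa,\rho)$ and $W^k\to W$ in law. Then $\eta^k\to\eta$ in law.*

For example, Lehmkuehler [Leh21] proved that the driving functions of suitable $\mathrm{CLE}_\kappa$ explorations converge to those of the $\mathrm{CLE}_4$ explorations as $\kappa\uparrow4$. Theorem 1.3 upgrades this to convergence of the curves.

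Continuity in $\rho$ for one-sided light cones is [MS19, Theorem 1.3]. That statement includes the terminal time, whereas ours concerns bounded time intervals. We also do not extend the light cone description of the range in [MS19, Theorem 1.2].

The idea of the proof is as follows. Consider the hyperbolic geodesic from $\infty$ to the tip, cut into pieces of unit hyperbolic length. The method of [RS05] shows that the Euclidean lengths of the pieces decay geometrically, which is false on the critical lines. We instead bound the *number* of pieces of each Euclidean size.

To do so, we read an independent free boundary GFF along the geodesic. If the geodesic is fixed and has many pieces of similar size, the resulting sequence spends a long time near its future maximum. If we also average over the geodesic, the reverse SLE/GFF coupling says that the sequence is a Gaussian random walk. A random walk is exponentially unlikely to behave in this way, whatever its drift.

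The reverse coupling is due to Sheffield [She16]. Its version with a force point, and the passage from $\rho$ to $\rho+4$ under time reversal, are developed in [DMS21], and in [KM24] for one-sided light cones. We prove the side-swapping version that we need. Kavvadias, Miller and Schoug [KMS21] used the radial part of the field to measure the bottlenecks of $\mathrm{SLE}_8$, taking the curve and its ball-filling property as input. Our main new ingredient is the counting estimate of Proposition 3.7, which needs no such input.

### Outline

Section 2 defines the processes and collects estimates for conformal maps and random walks. Section 3 proves the counting estimate and deduces Theorems 1.1 and 1.3 and the upper bounds in Theorem 1.2. Section 4 shows that Hölder continuity fails on the critical lines.

## 2 Preliminaries

Constants $c,C\in(0,\infty)$ may change from line to line and may depend on the parameters.

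### 2.1 $\mathrm{SLE}_\kappa^\beta(\rho)$ processes

We follow [She09, Section 3] and [MSW17, Section 3]. Under $\mathbf P_x$, let $X$ start at $x$, and let $|X|/\sqrt\kappa$ be an instantaneously reflecting Bessel process of dimension $\delta$. The excursions of $X$ from $0$ have independent signs, positive with probability $(1+\beta)/2$.

Let $p_t$ be the transition density of $|X|$, and $p_t^0$ that of $|X|$ killed at $0$. Then $X$ is a strong Markov process with transition density
$$p^0_t(|x|,|y|)\mathbf 1_{xy>0}+\tfrac12(1+\beta\operatorname{sgn}y)\,(p_t-p_t^0)(|x|,|y|). \tag{2.1}$$
It is therefore reversible with respect to $\mathfrak m(dx)=(1+\beta\operatorname{sgn}x)|x|^{\delta-1}dx$. Its zero set has Lebesgue measure zero.

Define a Brownian motion $B$ by $d(X^2)=2\sqrt\kappa X\,dB+\kappa\delta\,dt$. Off the zero set,
$$dX=\sqrt\kappa\,dB+(\rho+2)X^{-1}dt. \tag{2.2}$$
The compensated integral of $1/X$ is the continuous additive functional
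$$A_t=\frac{X_t-X_0-\sqrt\kappa B_t}{\rho+2}\quad(\rho\ne-2),\qquad A_t=\lim_{\epsilon\to0}\int_0^t\frac{\mathbf 1_{|X_s|>\epsilon}}{X_s}\,ds+\mu\ell^0_t\quad(\rho=-2).$$
In the second case $X=X_0+\sqrt\kappa B$, and $\ell^y$ denotes its local time at $y$. Put
$$W=X-X_0-2A,\qquad V=W-X.$$
Then $\mathrm{SLE}_\kappa^\beta(\rho)$ is the solution of $\partial_tg_t=2/(g_t-W_t)$, $g_0(z)=z$, under $\mathbf P_0$. It satisfies Brownian scaling.

Fix a smooth odd function $\chi$ which vanishes near $0$ and satisfies $\chi(x)=x$ for $|x|\ge1$. Let $\chi_\epsilon(x)=\epsilon\chi(x/\epsilon)$ and $\mathcal L=\frac\kappa2\partial_x^2+\frac{\rho+2}x\partial_x$. Since $\chi_\epsilon$ vanishes near $0$, (2.2) gives
$$d\chi_\epsilon(X)=\sqrt\kappa\,\chi_\epsilon'(X)\,dB+\mathcal L\chi_\epsilon(X)\,dt. \tag{2.3}$$
Letting $\epsilon\to0$ shows, for $\rho\neq-2$, that $A_t$ is a limit in probability of integrals $\int_0^ta_\epsilon(X_s)ds$ with $a_\epsilon$ bounded and deterministic. For $\rho=-2$ this follows from the definition.

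Before the first zero $T_0$ of $X$, the time change $u=\int_0^tX_s^{-2}ds\in[0,\infty)$ gives Lamperti's representation
$$X=X_0\exp\big(b_u+(\rho+2-\tfrac\kappa2)u\big),\qquad dA=X\,du, \tag{2.4}$$
where $b$ is a Brownian motion of variance $\kappa$.

**Lemma 2.1.** *Under $\mathbf P_0$, the function $W$ is almost surely locally $\frac13$-Hölder, and $\sup_{[0,1]}(|W|+|X|)$ has finite mean. Moreover, there is $a<\infty$ such that*
$$\mathbf P_x\big[\operatorname{osc}_{[0,y^2]}W+\operatorname{osc}_{[0,y^2]}X\le ay\big]\ge\tfrac12\qquad\text{for all }x\in\mathbf R,\ y>0. \tag{2.5}$$

*Proof.* For $\rho\ne-2$, $W$ is a linear combination of $X$ and $B$, so the first assertion follows from standard properties of Bessel processes. For $\rho=-2$, use Tanaka's formula and the identity [RY99, Chapter VI]
$$\frac\kappa2\,\mathrm{P.V.}\!\int_0^t\frac{ds}{X_s}=X_t\log|X_t|-X_t-\int_0^t\log|X_s|\,dX_s.$$
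Here $\int_0^T|\log|X_s||^pds$ has finite mean for all $p$ and $T$.

In (2.5) we may take $y=1$, by scaling. For large $|x|$ the bound follows from (2.2), because the drifts are bounded while $|X|\ge1$. For $x$ in a bounded set, the oscillations before $T_0$ are tight by (2.4), since $\rho+2-\frac\kappa2<0$. After $T_0$ the increments have law $\mathbf P_0$. ∎

### 2.2 Conformal maps

For a univalent map $f:\mathbf H\to\mathbf H$ and $j\in\mathbf Z$, put
$$z_j=f(ie^{-j}),\qquad r_j=e^{-j}|f'(ie^{-j})|.$$
The Schwarz–Pick lemma and Koebe's theorems give the following, with universal constants.

- We have $r_j\le\operatorname{Im}z_j$ and $r_{j+1}\asymp r_j$.
- The arc $f(i[e^{-j-1},e^{-j}])$ has length at most $Cr_j$.
- The discs $B(z_j,r_j/16)$ are disjoint, since they lie in the images of the disjoint discs $B(ie^{-j},e^{-j}/4)$.

For $0\le j\le n$, define
$$D_{j,n}=\operatorname{diam}\{z_j,\dots,z_n\}+\max_{j\le k\le n}r_k,\qquad q_{j,n}=\frac{r_j}{D_{j,n}}\le1,\qquad J_n=\sum_{j=0}^nq_{j,n}^{1/2}.$$
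A long thin corridor along the geodesic makes $J_n$ large.

For a Loewner chain with $W_0=0$, set $f_{s,t}(z)=g_s(g_t^{-1}(z+W_t))-W_s$ and $f_t=f_{0,t}$. Then $f_t=f_s\circ f_{s,t}$. We write $z_j(t)$, $r_j(t)$ and so on for the quantities attached to $f_t$. The reverse Loewner equation gives the standard bounds
$$\begin{gathered}y\le\operatorname{Im}f_{s,t}(iy)\le\sqrt{y^2+4(t-s)},\qquad|\operatorname{Re}f_{s,t}(iy)|\le\operatorname{osc}_{[s,t]}W,\\ \big|\log|f_{s,t}'(iy)|\big|\le\log\big(\operatorname{Im}f_{s,t}(iy)/y\big).\end{gathered} \tag{2.6}$$
In particular, for $t\le1$ and $n\geq 0$,
$$r_0(t)\ge e^{-1},\qquad r_n(t)\le\sqrt5,\qquad D_{0,n}(t)\le C\big(1+\sup\nolimits_{[0,1]}|W|\big). \tag{2.7}$$

**Lemma 2.2.** *Suppose that $0\le t-s\le e^{-2n}$ and $\operatorname{osc}_{[s,t]}W\le ae^{-n}$. Then for $0\le j\le n$,*
$$r_j(t)\asymp r_j(s),\qquad|z_j(t)-z_j(s)|\le Cr_j(s),\qquad D_{j,n}(t)\asymp D_{j,n}(s),$$
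*with constants depending only on $a$.*

*Proof.* By (2.6), $f_{s,t}$ moves $ie^{-j}$ a bounded hyperbolic distance and has derivative of order one there. Apply Koebe's distortion theorem to $f_s$. ∎

### 2.3 Gaussian random walks

The estimates for the critical cases have to be uniform in the drift.

**Lemma 2.3.** *Let $S$ have independent $N(b,\sigma^2)$ steps and start at $-x\le0$. For $\theta>0$, put $w_n(x)=\mathbf E[e^{\theta S_n};\max_{j\le n}S_j\le0]$. Then*
$$w_n(x)\le C(1+x)^2(n+1)^{-3/2},\qquad\sum_{n\ge0}w_n(x)\le C,$$
*where $C$ depends only on $\theta$ and $\sigma$. If $b\ne0$, then for each $\epsilon>0$ there is $c>0$ such that $w_n(x)\le e^{\epsilon x-cn}$.*

*Proof.* The law of the bridge from $-x$ to $-y$ in $n\geq1$ steps does not depend on $b$. By the classical ballot estimate, it stays nonpositive with probability at most $C(1+x)(1+y)/n$. The walk killed above $0$ therefore has density at most $C(1+x)(1+y)n^{-3/2}$ at $-y$. This gives the first bound.

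Restart the walk at its first visit to $[-k-1,-k]$. The density bound shows that the killed walk makes at most $C(1+k)^2$ expected visits to this interval. Summing against $e^{-\theta k}$ gives the second bound.

For the last one, use $w_n(x)\le\mathbf Ee^{\theta'S_n}$, where $\theta'$ is small and has the sign opposite to $b$. ∎

Given $\theta>0$ and a sequence $S$, define
$$\mathcal G_n(S)=\sum_{j=0}^n\exp\Big(-\theta\big(\max_{j\le k\le n}S_k-S_j\big)\Big).$$

**Lemma 2.4.** *Let $S$ have independent Gaussian steps of variance $2$, whose mean takes one value for the first $m$ steps and another value afterwards. There is $c>0$, depending only on $\theta$, such that for all $n,K,L\ge0$,*
$$\mathbf P\Big[\mathcal G_n(S)\ge K,\ \max_{j\le n}S_j-S_n\le L\Big]\le2^{L+1}e^{-cK}.$$

*Proof.* Put $\hat S_i=S_{n-i}-S_n$ and $\hat M_i=\max_{k\le i}\hat S_k$. For integers $l\ge0$, let
$$Y_l=\sum_{i=0}^ne^{-\theta(\hat M_i-\hat S_i)}\mathbf 1\{l\le\hat M_i<l+1\}.$$
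The $i$th term is at most $e^\theta e^{\theta(\hat S_i-l-1)}\mathbf 1\{\hat M_i\le l+1\}$. Apply Lemma 2.3 on each stretch of constant drift. It shows that, given $\hat S_0,\dots,\hat S_i$, the terms of index at least $i$ have expected sum at most $C$.

Let $T_l$ be the first time that $\hat M\ge l$, capped at $n$. Expanding $Y_l^p$ and conditioning successively, we find that its conditional mean at time $T_l$ is at most $p!\,C^p$. So the conditional mean of $e^{cY_l}$ is at most $2$ when $c=1/(2C)$.

The variables $Y_0,\dots,Y_{l-1}$ are known at time $T_l$. Hence $\mathbf E\exp(c\sum_{l\le L}Y_l)\le2^{L+1}$. On $\{\hat M_n\le L\}$ we have $\sum_{l\le L}Y_l=\mathcal G_n(S)$, and Markov's inequality concludes. ∎

## 3 The reverse GFF coupling and continuity

Section 3.1 finds the law of the field along the geodesic when the chain is averaged out. Section 3.2 studies the same field for a fixed geodesic. We compare the two in Section 3.3 and prove the theorems in Section 3.4. Throughout,
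$$Q=\frac2{\sqrt\kappa}+\frac{\sqrt\kappa}2,\qquad\alpha=\frac{\rho+2}{\sqrt\kappa},\qquad v_1=Q-\alpha=\frac{\kappa-2\rho}{2\sqrt\kappa},\qquad v_2=\frac{\kappa+8}{2\sqrt\kappa}.$$
Note that $Q\ge2$, and that $v_1>0$ by (1.1).

### 3.1 The coupling

Under $\mathbf P_x$, define the reverse flow by
$$U_s=X_s-X_0+2A_s,\qquad\partial_sF_s=\frac{-2}{F_s-U_s},\qquad F_0(z)=z,\qquad\phi_s=F_s-U_s.$$
Let $\mathbf P_{\mathfrak m}=\int\mathbf P_x\,\mathfrak m(dx)$. Under this measure $(X_{t-s})_{s\le t}$ has the same law as $(X_s)_{s\le t}$. Since $A$ is a limit of occupation integrals, its value on the reversed path is $A_t-A_{t-s}$. The function $U$ of the reversed path is thus $W_{t-s}-W_t$. It follows that
$$(f_{t-s,t},X_{t-s})_{s\le t}\overset d=(\phi_s,X_s)_{s\le t}\qquad\text{under }\mathbf P_{\mathfrak m}. \tag{3.1}$$

**Lemma 3.1.** *For $z\in\mathbf H$, the process*
$$M_s(z)=\frac2{\sqrt\kappa}\log\phi_s(z)-\frac{\rho+4}{\sqrt\kappa}\log(\phi_s(z)+X_s)+Q\log\phi_s'(z)$$
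*satisfies $dM_s(z)=-2\phi_s(z)^{-1}dB_s$ for all $s\ge0$.*

*Proof.* Write $Z=\phi_s(z)$ and $Y=Z+X$. Both have imaginary part at least $\operatorname{Im}z$. We have $d\log\phi'=2Z^{-2}ds$. Off the zero set of $X$,
$$d\log Z=-\frac{\sqrt\kappa}ZdB-\frac{2+\kappa/2}{Z^2}ds-\frac{\rho+4}{XZ}ds,\qquad d\log Y=-\frac2{XZ}ds.$$
This gives the formula off the zero set. It remains to show that the zero set contributes nothing.

Suppose that $\rho\ne-2$. Let $\Sigma=F_s(z)+((\rho+4)X_0+2\sqrt\kappa B)/(\rho+2)$, which is a semimartingale. Then $2\log Z-(\rho+4)\log Y=\Phi(X,\Sigma)$, where
$$\Phi(\xi,\zeta)=2\log\Big(\zeta-\frac{\rho+4}{\rho+2}\xi\Big)-(\rho+4)\log\Big(\zeta-\frac2{\rho+2}\xi\Big).$$
Observe that $\partial_\xi\Phi(0,\zeta)=0$. Apply Itô's formula to $\Phi(\chi_\epsilon(X),\Sigma)$, using (2.3). On $\{|X|>\epsilon\}$ the integrands are those computed above. On $\{|X|\le\epsilon\}$ they are bounded uniformly in $\epsilon$, since there $\partial_\xi\Phi=O(\epsilon)$ and $\mathcal L\chi_\epsilon=O(1/\epsilon)$. Now let $\epsilon\to0$.

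Suppose that $\rho=-2$, and take $\Phi(\xi,\zeta)=2\log(\zeta-\xi)-2\log\zeta$. The process $\Phi(\chi_\epsilon(X),Y)$ vanishes when $X$ is near $0$, so Itô's formula applies to it. On $\{|X|\le\epsilon\}$ the integrands are again bounded, apart from the term $-\kappa\chi_\epsilon''(X)/Y$. By the occupation formula, its integral is
$$-\int\chi_\epsilon''(y)\int_0^sY_u^{-1}\,d\ell^y_u\,dy.$$
The inner integral is continuous in $y$. The function $\chi_\epsilon''$ is odd, supported in $[-\epsilon,\epsilon]$, and bounded in $L^1$. So this term also tends to $0$. ∎

Let $h$ be a free boundary GFF on $\mathbf H$, independent of $X$. On signed measures of total mass zero, its covariance kernel is
$$G(z,w)=-\log|z-w|-\log|z-\bar w|.$$
We only use differences of averages of $h$, so its additive constant plays no role.

Let $\sigma_{x,s}$ be the uniform probability measure on the semicircle of radius $s$ about $x\in\mathbf R$. Then
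$$\int G(z,w)\,\sigma_{x,s}(dw)=-2\log\max(|z-x|,s). \tag{3.2}$$
Put $\nu_j=\sigma_{0,e^{-j}}$. For univalent $f:\mathbf H\to\mathbf H$ and $x\in\mathbf R$, define $h_j=(h,f_*\nu_j)$ and
$$\Psi_j^{f,x}=h_j+\int\Big(\frac2{\sqrt\kappa}\log|f|-\frac{\rho+4}{\sqrt\kappa}\log|f+x|+Q\log|f'|\Big)d\nu_j-Qj.$$

These averages are well defined, and the following estimates hold uniformly in $f$:
$$\Psi_j^{f,0}=h_j+Q\log r_j-\alpha\log|z_j|+O(1), \tag{3.3}$$
$$G(f_*\nu_j,f_*\nu_k)=-\log(|z_j-z_k|+r_j+r_k)-\log|z_j-\bar z_k|+O(1), \tag{3.4}$$
$$G(f_*\nu_j,\sigma_{x,s})=-2\log\max(|z_j-x|,s)+O(1). \tag{3.5}$$

To see this, let $r(w)=|f'(w)|\operatorname{Im}w$ and $\Delta(w,w')=|f(w)-f(w')|+r(w)+r(w')$. By Koebe and Schwarz–Pick, the functions
$$\log|f'(w)|,\quad\log|f(w)+x|,\quad\log|f(w)-\overline{f(w')}|,\quad\log\Delta(w,w')$$
are Lipschitz in the hyperbolic metric $d_{\mathbf H}$, with universal constants. The one-quarter theorem gives
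$$0\le\log\Delta(w,w')-\log|f(w)-f(w')|\le C+\log^+(1/d_{\mathbf H}(w,w')).$$
Finally, $\int d_{\mathbf H}(w,ie^{-j})\nu_j(dw)$ and $\iint\log^+(1/d_{\mathbf H})\,d\nu_jd\nu_k$ are uniformly bounded. This proves (3.3)–(3.5). It also shows, by dominated convergence, that all means and covariances are limits of those obtained by replacing each $\nu_j$ with its normalized restrictions to compact subarcs.

**Lemma 3.2.** *Let $\tau$ be a bounded stopping time for $X$ under $\mathbf P_x$, and let $\Psi=\Psi^{\phi_\tau,X_\tau}$. Then $(\Psi_j-\Psi_0)_{j\ge0}$ has the law of*
$$\sqrt2\,\tilde B_j-v_2j+(v_2-v_1)\min\big(j,\log^+(1/|x|)\big),$$
*where $\tilde B$ is a standard Brownian motion.*

*Proof.* This is the argument of [She16]. Let $\nu$ be a linear combination of truncated semicircle measures, of total mass zero. Put $N_s=\int\operatorname{Re}M_s\,d\nu$, and let $\mathcal E_s\ge0$ be the variance of $(h,(\phi_s)_*\nu)$ given $X$. The Loewner equation gives
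$$\partial_sG(\phi_s(z),\phi_s(w))=-\operatorname{Re}\frac2{\phi_s(z)}\operatorname{Re}\frac2{\phi_s(w)}.$$
By Lemma 3.1, $\langle N\rangle_s=\mathcal E_0-\mathcal E_s$. So $\exp(iN_s-\mathcal E_s/2)$ is a bounded martingale.

Apply optional stopping and remove the truncation. We find that the increments of $\Psi$ have the same characteristic function as those of $\Psi^{\mathrm{id},x}$. The law of the latter is read off from (3.2). ∎

### 3.2 The field along a fixed geodesic

In this subsection $f$ is deterministic and $\Psi=\Psi^{f,0}$. No constant depends on $f$. For an interval $I\subset\mathbf R$ with midpoint $x$, put $h_I=(h,\sigma_{x,|I|})$.

The next lemma uses the usual barrier method for branching random walks. The barrier is needed because $Q$ may equal $2$.

**Lemma 3.3.** *For every interval $I$ and every $R\ge0$,*
$$\mathbf P\Big[h_k-h_I+2\log\frac{r_k}{|I|}>R\ \text{ for some }k\text{ with }z_k\in I\times(0,|I|]\Big]\le Ce^{-R}.$$

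*Proof.* By scaling we may take $|I|=1$. For dyadic subintervals $I'$ of $I$, put $S_{I'}=h_{I'}-h_I+2\log|I'|$. Along a branch of the dyadic tree the semicircles are nested. So by (3.2) these variables form a walk $(S_l)$ with independent $N(-2\log2,2\log2)$ steps.

The process $2^le^{S_l}$ is a martingale. Weighting by it gives a law $\mathbf P^*$ under which the walk is centered. Let $T$ be the first passage time above $R$. Then
$$\mathbf P[S_{I'}>R\text{ for some }I']\le\sum_l2^l\,\mathbf P[T=l]\le e^{-R}. \tag{3.6}$$

Each $z_k$ under consideration lies in a box $I'\times(|I'|/2,|I'|]$. Put $\Phi_k=h_k-h_I+2\log r_k$ and $\xi=h_k-h_{I'}$, so that
$$\Phi_k=S_{I'}+\xi+2\log(r_k/|I'|).$$
By (3.4) and (3.5), $\operatorname{Var}\xi=\log(|I'|/r_k)+O(1)$, and $\operatorname{Cov}(\xi,S_{I''})=O(1)$ for all dyadic $I''\supseteq I'$. Weighting by $e^{2\xi}$ therefore shifts each such $S_{I''}$ by $O(1)$. Hence
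$$\mathbf E\Big[e^{2\Phi_k};\max_{I''\supseteq I'}S_{I''}\le R\Big]\le C\frac{r_k^2}{|I'|^2}\,\mathbf E\Big[e^{2S_{I'}};\max_{I''\supseteq I'}S_{I''}\le R+C\Big].$$

The discs $B(z_k,r_k/16)$ are disjoint, so the sum of $r_k^2$ over one box is at most $C|I'|^2$. The sum of the left sides over all $k$ is thus at most
$$C\sum_l2^l\,\mathbf E\big[e^{2S_l};\max_{i\le l}S_i\le R+C\big]=C\sum_l\mathbf E^*\big[e^{S_l};\max_{i\le l}S_i\le R+C\big]\le Ce^R,$$
by Lemma 2.3. Markov's inequality and (3.6) finish the proof. ∎

**Lemma 3.4.** *There is $C_0$ such that for all $0\le j\le n$,*
$$\mathbf P\Big[\max_{j\le k\le n}\Psi_k-\Psi_j>C_0\big(1+\log(1/q_{j,n})\big)\Big]\le\frac1{10}.$$

*Proof.* Scaling $f$ does not change the law of the increments of $\Psi$, so assume that $D_{j,n}=1$. Put $q=r_j=q_{j,n}$. For $j\le k\le n$ we have $r_k\le1$ and $|z_k-z_j|\le1$, and hence $\sum_{k=j}^nr_k^2\le C$. By (3.4),
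$$\operatorname{Var}(h_k-h_j)=\log\frac{(|z_j-z_k|+r_j+r_k)^2}{r_jr_k}+\log\Big(1+\frac{|z_j-z_k|^2}{4\operatorname{Im}z_j\operatorname{Im}z_k}\Big)+O(1). \tag{3.7}$$

*Case 1: $\operatorname{Im}z_j\ge2$.* Here $|z_k|\asymp|z_j|$. By (3.3), (3.7) and $Q\ge2$,
$$\mathbf Ee^{2(\Psi_k-\Psi_j)}\le C(r_k/q)^{2Q}(qr_k)^{-2}\le Cr_k^2q^{-2Q-2}.$$
Sum over $k$ and apply Markov's inequality.

*Case 2: $\operatorname{Im}z_j<2$ and $|x|\ge2$, where $x=\operatorname{Re}z_j$.* Let $I=[x-\frac32,x+\frac32]$ and $\bar\Psi=h_I-\alpha\log|x|$. By (3.3)–(3.5), the Gaussian variable $\Psi_j-\bar\Psi$ has mean and variance $O(1+\log(1/q))$. For $j\le k\le n$, the point $z_k$ lies in $I\times(0,3]$ and $|z_k|\asymp|x|$. So Lemma 3.3 and $Q\geq 2$ give $\mathbf P[\max_k\Psi_k-\bar\Psi>R]\le Ce^{-R}$. These two facts imply the claim.

*Case 3: $\operatorname{Im}z_j<2$ and $|x|<2$.* Let $I_l=[-4e^{-l},4e^{-l}]$ and $\bar\Psi=h_{I_0}$. Since $q\le|z_j|\le3$, the variable $\Psi_j-\bar\Psi$ again has mean and variance $O(1+\log(1/q))$. Each $z_k$ satisfies $4e^{-l-1}<|z_k|\le4e^{-l}$ for some $l\ge0$, and then
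$$\Psi_k-\bar\Psi\le\Big(h_k-h_{I_l}+2\log\frac{r_k}{|I_l|}\Big)+(h_{I_l}-h_{I_0})-v_1l+C.$$
The second bracket is $N(0,2l)$. By Lemma 3.3 and a Gaussian tail bound, the probability that either bracket exceeds $R+v_1l/2$, for some $k$ at this scale, is at most $Ce^{-cR-cl}$. Sum over $l$ and take $R$ large. ∎

From now on we take $\theta=1/(2C_0)$ in the definition of $\mathcal G_n$. For $L\ge1$ and $K\ge0$, let
$$\mathcal B(n,L,K)=\big\{f:\ D_{0,n}\le e^L\min(r_0,r_n),\ J_n\ge K\big\}.$$

**Lemma 3.5.** *If $f\in\mathcal B(n,L,K)$, then with probability at least $\frac12$,*
$$\max_{0\le j\le n}\Psi_j-\Psi_0\le CL,\qquad\Psi_n-\Psi_0\ge-CL,\qquad\mathcal G_n(\Psi)\ge cK.$$

*Proof.* The first inequality fails with probability at most $\frac1{10}$, by Lemma 3.4 with $j=0$. By (3.3), (3.7) and $r_j\le\operatorname{Im}z_j$, the variable $\Psi_n-\Psi_0$ has mean and variance $O(L)$. So the second inequality also fails with probability at most $\frac1{10}$, if $C$ is large.

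Call $j$ bad if the event in Lemma 3.4 occurs. Any other $j$ contributes at least $e^{-1/2}q_{j,n}^{1/2}$ to $\mathcal G_n(\Psi)$. The sum of $q_{j,n}^{1/2}$ over bad $j$ has mean at most $J_n/10$, so it exceeds $J_n/2$ with probability at most $\frac15$. ∎

### 3.3 The counting estimate

Let $E(n,L,K)$ be the event that some $t\in[0,1]$ satisfies $f_t\in\mathcal B(n,L,K)$ and $|X_t|\le e^L$.

**Proposition 3.6.** *For all $n\ge0$, $L\ge1$ and $K\ge0$,*
$$\mathbf P_0[E(n,L,K)]\le e^{CL}\min\big\{(n+1)^{-3/2},\,(n+1)e^{-cK}\big\}. \tag{3.8}$$
*If $(\kappa,\rho)$ is not critical, this probability is also at most $e^{CL-cn}$.*

*Proof.* *Step 1: passing to the reverse flow.* Apply the strong Markov property at the first time that the defining condition holds. By (2.5) and Lemma 2.2, with conditional probability at least $\frac12$ the condition continues to hold for time $e^{-2n}$, with $L+C$ and $K/C$ in place of $L$ and $K$. Writing $\mathcal B=\mathcal B(n,L+C,K/C)$ and $R=e^{L+C}$, we get
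$$\mathbf P_0[E(n,L,K)]\le2e^{2n}\int_0^2\mathbf P_0[f_t\in\mathcal B,\ |X_t|\le R]\,dt.$$

The mass $\mathbf P_{\mathfrak m}[|X_0|\le1,\ T_0\le1]$ is positive and does not depend on $\beta$. By the strong Markov property at $T_0$, the last integral is at most
$$C\int_0^3\mathbf P_{\mathfrak m}\big[|X_t|\le R,\text{ and }X_s=0,\ f_{s,t}\in\mathcal B\text{ for some }s\le t\big]\,dt.$$
Let $\tau=\inf\{s:X_s=0,\ \phi_s\in\mathcal B\}$. By (3.1),
$$\mathbf P_0[E(n,L,K)]\le Ce^{2n}\int_{-R}^R\mathbf P_x[\tau\le3]\,\mathfrak m(dx). \tag{3.9}$$

*Step 2: passing to a random walk.* Under $\mathbf Q_m$, let $S$ start at $0$ and take $m$ independent $N(-v_1,2)$ steps, followed by $n-m$ independent $N(-v_2,2)$ steps. Given $x$, take $m=\min(n,\lfloor\log^+(1/|x|)\rfloor)$. The process in Lemma 3.2 differs from this walk by a uniformly bounded deterministic sequence.

Apply Lemma 3.2 at $\tau\wedge3$. On $\{\tau\le3\}$ we have $X_\tau=0$ and $\phi_\tau\in\mathcal B$, so Lemma 3.5 applies conditionally on $X$. We obtain $\mathbf P_x[\tau\le3]\le2\mathbf Q_m[\mathcal A]$, where
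$$\mathcal A=\Big\{\max_{j\le n}S_j\le L',\ S_n\ge-L',\ \mathcal G_n(S)\ge cK\Big\},\qquad L'=CL.$$
The points $x\in[-R,R]$ with a given value of $m$ have $\mathfrak m$-measure at most $Ce^{2L-\delta m}$. Thus
$$\mathbf P_0[E(n,L,K)]\le e^{CL}\sum_{m=0}^ne^{2n-\delta m}\mathbf Q_m[\mathcal A]. \tag{3.10}$$

*Step 3: removing the exponential factor.* Put $\lambda=2/\sqrt\kappa$. A direct calculation gives
$$\lambda^2-\lambda v_1=\delta-2,\qquad(2\lambda)^2-2\lambda v_2=-2.$$
Tilt the first $m$ steps exponentially by $\lambda$ and the others by $2\lambda$. This gives the probability measure
$$d\mathbf Q_m^*=\exp(2\lambda S_n-\lambda S_m+2n-\delta m)\,d\mathbf Q_m.$$
Under $\mathbf Q_m^*$ the steps are independent Gaussians of variance $2$, and their two means are
$$\frac{8-\kappa+2\rho}{2\sqrt\kappa}\qquad\text{and}\qquad\frac{8-\kappa}{2\sqrt\kappa}. \tag{3.11}$$
Since $S_n\ge-L'$ on $\mathcal A$, (3.10) becomes
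$$\mathbf P_0[E(n,L,K)]\le e^{CL}\sum_{m=0}^n\mathbf Q_m^*\big[e^{\lambda(S_m-L')};\mathcal A\big]. \tag{3.12}$$

*Step 4: conclusion.* Each summand in (3.12) is at most $\mathbf Q_m^*[\mathcal A]\le e^{CL-cK}$, by Lemma 2.4. This proves the second bound in (3.8).

For the first bound, insert the factor $e^{2L'}e^{S_n-L'}$, which is at least $1$ on $\mathcal A$. Apply Lemma 2.3 to the last $n-m$ steps. This produces a factor $(1+L'-S_m)^2$, which is absorbed by $e^{\lambda(S_m-L')/2}$. Then apply Lemma 2.3 to the first $m$ steps. The summand is at most
$$e^{CL}(m+1)^{-3/2}(n-m+1)^{-3/2},$$
and the sum over $m$ is at most $e^{CL}(n+1)^{-3/2}$.

In the noncritical case both means in (3.11) are nonzero. Repeat the last argument using the exponential bound of Lemma 2.3, with $\epsilon=\lambda/2$. This gives $e^{CL-cn}$. ∎

**Proposition 3.7.** *Under $\mathbf P_0$ there is a random variable $\Lambda\ge1$ of finite mean such that, for all $t\in[0,1]$ and $n\ge0$, we have $D_{0,n}(t)\le e^\Lambda$ and*
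$$J_n(t)+\log(n+1)\le C\Big(\Lambda+\log^+\frac1{r_n(t)}\Big). \tag{3.13}$$
*In the noncritical case, $\log(n+1)$ may be replaced by $n$.*

*Proof.* By (3.8), we can choose $C_1$ and then $C_2$ so that for all integers $L\ge1$,
$$\sum_{n+1>e^{C_1L}}\mathbf P_0[E(n,L,0)]+\sum_{n+1\le e^{C_1L}}\mathbf P_0[E(n,L,C_2L)]\le e^{-L}.$$
Let $\Lambda$ be the least positive integer with the following properties:

- none of the events in these sums occurs for any $L\ge\Lambda$;
- $|X_t|\le e^\Lambda$ and $D_{0,n}(t)\le e^{\Lambda-1}$ for all $t\le1$ and $n\geq0$.

By Lemma 2.1 and (2.7), $\Lambda$ has finite mean.

Given $t$ and $n$, put $L=\Lambda+\lceil\log^+(1/r_n(t))\rceil$. Then $f_t\in\mathcal B(n,L,0)$, so $\log(n+1)\le C_1L$ and $J_n(t)<C_2L$. In the noncritical case, split the sums at $n=C_1L$ instead. ∎

### 3.4 Continuity, transience and dependence on the parameters

*Proof of continuity in Theorem 1.1 and of the upper bounds in Theorem 1.2.* By scaling it suffices to consider $t\in[0,1]$. By (3.13) and (2.7),
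$$r_n(t)\le Ce^\Lambda(n+1)^{-c},$$
and $r_n(t)\le Ce^\Lambda e^{-cn}$ in the noncritical case.

Fix $\epsilon\in(0,3]$, and let $n$ be the last nonnegative index with $r_n(t)\ge\epsilon$, if there is one. Every $j\geq0$ with $r_j(t)\ge\epsilon$ contributes at least $(\epsilon e^{-\Lambda})^{1/2}$ to $J_n(t)$. By (3.13), the number of such $j$ is at most
$$Ce^{\Lambda/2}\epsilon^{-1/2}\big(\Lambda+\log^+(1/\epsilon)\big)\le Ce^\Lambda\epsilon^{-2/3}.$$
Summing over dyadic sizes gives, for every $\epsilon>0$,
$$\sum_{j\ge0:\ r_j(t)\le\epsilon}r_j(t)\le Ce^\Lambda\epsilon^{1/3}. \tag{3.14}$$
Combining this with the bound on $r_n(t)$, we get
$$\sup_{t\le1}\sum_{j\ge n}r_j(t)\le Ce^{2\Lambda}\omega_n, \tag{3.15}$$
where $\omega_n=(n+1)^{-c}$ in general and $\omega_n=e^{-cn}$ in the noncritical case.

Hence $f_t(iy)$ converges as $y\downarrow0$, uniformly in $t\le1$. The limit $\eta$ is continuous. By [RS05, Theorem 4.1], a Loewner chain for which this limit exists and is continuous is generated by it.

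For small $|t-s|$, let $n$ be the largest integer with $e^{-n}\ge|t-s|^{1/4}$. Since $W$ is $\frac13$-Hölder, Lemma 2.2 applies. With (3.15) it gives $|\eta(t)-\eta(s)|\le Ce^{2\Lambda}\omega_n$, which is the modulus claimed in each case. ∎

We turn to transience. We will see that a return close to the origin forces the geodesic to be wide at many scales. The next lemma limits how often this can happen.

Fix $\epsilon>0$. For $i,k\in\mathbf Z$, let $E_{i,k}$ be the event that
$$|z_j(t)|\le e^i\quad\text{and}\quad r_j(t)\ge\epsilon e^i\qquad\text{for some }t\in[e^{2k-2},e^{2k}]\text{ and }j\in\mathbf Z.$$

**Lemma 3.8.** *The number $N_\epsilon$ of $k\ge0$ for which $E_{-k,0}$ occurs has finite mean.*

*Proof.* By scaling, $\mathbf P_0[E_{-k,0}]=\mathbf P_0[E_{0,k}]$. Let $\Upsilon_t(w)=\operatorname{Im}g_t(w)/|g_t'(w)|$, set equal to $0$ once $w$ is swallowed. Before that time,
$$\partial_t\log\Upsilon_t(w)=-\frac{4(\operatorname{Im}g_t(w))^2}{|g_t(w)-W_t|^4}.$$
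So the area integral $\Theta_t=\int_{\mathbf H\cap B(0,3)}\Upsilon_t$ is bounded and nonincreasing.

Let $\tau$ be the first time which witnesses $E_{0,k}$, let $j$ be a corresponding index, and put $y=e^{-j}$. Then $y\le\operatorname{Im}z_j(\tau)\le1$ and $\epsilon\le r_j(\tau)\le1$. By Koebe's theorems, the set $f_\tau(B(iy,y/2))$ lies in $B(0,3)$ and has area at least $c\epsilon^2$, and $\Upsilon_\tau\ge c\epsilon$ on it.

With conditional probability at least $\frac12$, the oscillation of $W$ on $[\tau,\tau+y^2]$ is at most $ay$. On this event, every $w$ in the set satisfies $\operatorname{Im}g_t(w)\ge y/3$ and $|g_t(w)-W_t|\le Cy$ for $t\in[\tau,\tau+y^2/32]$. So $\log\Upsilon(w)$ drops by at least $c$ during that interval. For $k\ge0$, we conclude that
$$c\epsilon^3\,\mathbf P_0[E_{0,k}]\le\mathbf E_0\big[\Theta_{e^{2k-2}}-\Theta_{e^{2k+2}}\big].$$
The right side is summable in $k$. ∎

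*Proof of transience in Theorem 1.1.* Let
$$d=\log^+\Big(1\big/\min_{e^{-2}\le t\le1}|\eta(t)|\Big)\in[0,\infty].$$
We claim that $d\le\Lambda+2N_\epsilon+C$ for a suitable deterministic $\epsilon$.

Suppose that $|\eta(t)|\le e^{-l}$ for some $t\in[e^{-2},1]$ and some integer $l\ge\Lambda+C$, where $C$ is large. We omit $t$ from the notation. Let $n$ be the last index with $r_n\ge e^{-9l}$. By (3.14) and (3.13),
$$r_n+|z_n-\eta(t)|\le C\sum_{j>n}r_j\le e^{-l},\qquad J_n\le Cl.$$

Write $D_j=D_{j,n}$ and $q_j=q_{j,n}$. We have $cr_j\le D_{j+1}\le D_j\le D_{j+1}+Cr_j$. So the interval $[\log D_{j+1},\log D_j]$ has length at most $Cq_j$. These intervals, for $0\le j<n$, cover $[-l,-1]$, since $D_0\ge e^{-1}$ and $D_n=r_n\le e^{-l}$.

The intervals with $q_j<\epsilon_0$ have total length at most $C\epsilon_0^{1/2}J_n$. This is at most $l/4$ for a small deterministic $\epsilon_0$. Consequently, for at least $l/2$ integers $i\in[1,l-1]$, the interval $[-i-1,-i]$ meets an interval with $q_j\ge\epsilon_0$. For such a pair $i,j$ we have $D_j\asymp e^{-i}$, and therefore
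$$|z_j|\le D_j+|z_n|\le Ce^{-i},\qquad r_j\ge c\epsilon_0e^{-i}.$$
Thus $E_{-i+i_0,0}$ occurs, for deterministic $i_0$ and $\epsilon$. Hence $N_\epsilon\ge l/2-i_0$, which proves the claim.

It follows that $\mathbf E_0d<\infty$. By scaling,
$$\sum_{k\ge1}\mathbf P_0\Big[\min_{[e^{2k-2},e^{2k}]}|\eta|\le e^{k/2}\Big]=\sum_{k\ge1}\mathbf P_0[d\ge k/2]<\infty.$$
The Borel–Cantelli lemma gives $|\eta(t)|\to\infty$. ∎

*Proof of Theorem 1.3.* Suppose that $(\kappa_k,\rho_k)\to(\kappa,\rho)$ within (1.1) and that $W^k\to W$ in law. The constants in (3.8), in (3.13) and in the general case of (3.15) depend on only two things: a compact subset of (1.1) containing $(\kappa_k,\rho_k)$, and the number $a$ in (2.5).

The laws of $\sup_{[0,1]}(|W^k|+|X^k|)$ are tight. So the proof of Lemma 2.1 gives one value of $a$ for all $k$, and the variables $\Lambda^k$ are tight. By (3.15),
$$\sup_{t\le1}|\eta^k(t)-f^k_t(ie^{-n})|\to0\qquad\text{as }n\to\infty,$$
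in probability and uniformly in $k$. For fixed $n$, the path $t\mapsto f_t(ie^{-n})$ is a continuous function of $W$ in the uniform topology. Therefore $\eta^k\to\eta$ in law on $[0,1]$, and by scaling on every bounded interval.

It remains to check that the driving functions converge in the two cases named in the theorem. For $\rho=-2$ this is clear from the definition. For $\rho\ne-2$, we have $W=(\rho X+2\sqrt\kappa B)/(\rho+2)$. The law of $X$ is continuous in $(\kappa,\rho,\beta)$, by (2.1) and tightness of Bessel processes. By (2.3), $\sqrt\kappa B_t$ differs from
$$\chi_\epsilon(X_t)-\int_0^t\mathcal L\chi_\epsilon(X_s)\,ds$$
by a martingale whose bracket is at most $C\int_0^t\mathbf 1_{|X_s|\le\epsilon}\,ds$. The displayed expression is a continuous function of $(X,\kappa,\rho)$. The mean of the bracket tends to $0$ with $\epsilon$, locally uniformly in the parameters. So the law of $(X,B)$ is continuous, and hence so is that of $W$. ∎

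## 4 Behavior on the critical lines

It remains to disprove Hölder continuity in the critical cases. We use two deterministic facts.

First, if $W$ generates a curve $\eta$, then $W_{\sigma+\cdot}-W_\sigma$ generates a curve $\tilde\eta$ for each $\sigma\geq0$, and $\eta(\sigma+\cdot)=f_\sigma\circ\tilde\eta$ [Yua20]. In particular the curve exists under $\mathbf P_x$ for every $x$ that $X$ can reach from $0$.

Second, the Beurling and Koebe estimates give the standard bound
$$\operatorname{diam}\tilde\eta(I)\le C\big(\operatorname{diam}\eta(\sigma+I)\big)^{1/2}, \tag{4.1}$$
whenever $I$ is an interval with $\sigma+I\subset[0,1]$ and the diameter on the right is at most $1$.

**Lemma 4.1.** *Let $\rho=\frac\kappa2-4$, and start $X$ at a reachable point with $|X_0|=1$. For large $N$, with probability at least $cN^{-1/2}$, there is $s<T_0$ such that*
$$T_0-s\le e^{-N},\qquad\operatorname{diam}\eta([s,T_0])\ge\frac1{100N}.$$

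*Proof.* By reflection we may take $X_0=-1$, so that $V_t=g_t(1)$ until $T_0$. In the clock $u$ of (2.4), we have $|X|=e^{b_u-2u}$. For a point $z$, put $Y=g_t(z)-V_t$ and $p=e^{2u}Y$. The Loewner equation reads
$$\frac{dY}{du}=-\frac{2Y}{1+Y/|X|},\qquad\frac{dp}{du}=\frac{2p^2}{e^{b_u}+p}. \tag{4.2}$$

First take $z>1$. Then $\xi=\log(Y/|X|)$ satisfies
$$d\xi=\frac{2e^\xi}{1+e^\xi}\,du-db.$$
The drift is positive and tends to $2$ at $+\infty$, so $\xi\to\infty$ at linear speed almost surely. By (4.2), $Y$ has a positive limit. Thus the point $1$ is swallowed at time $T_0$, but no point to its right is. Hence $1\in\eta([0,T_0])$.

Now consider the event that $b_u\ge-1$ for $u\le N$ and $b_u\le u$ for $u\ge N$. Its probability is at least $cN^{-1/2}-Ce^{-cN}$. Let $s$ be the time at which $u=N$. On this event,
$$T_0-s=\int_N^\infty e^{2b_u-4u}du\le e^{-N}.$$

Let $|z-1|\le1/(100N)$. As long as $u\le N$ and $|p|\le1/(50N)$, (4.2) gives $|dp/du|\le4e/(50N)^2$. So $|p|$ does not reach $1/(50N)$ by $u=N$. Consequently $|Y|\le|X|/2$ up to time $s$, and $z$ is not swallowed by then. The curve is therefore at distance at least $1/(100N)$ from $1$ at time $s$, and it visits $1$ during $[s,T_0]$. ∎

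*Completion of the proof of Theorem 1.2.* Suppose first that $\rho=\frac\kappa2-4$. Fix $T\in(0,1]$ and put $\epsilon=e^{-\sqrt N}$. Divide $X$ into independent cycles, each running from $0$ to $\{|X|=\epsilon\}$ and back to $0$. The duration of a cycle is $\epsilon^2$ times a variable with a polynomially decaying tail. So the first $N$ cycles end before time $T$ with probability tending to $1$.

With probability at least $1-(1-cN^{-1/2})^N$, which also tends to $1$, the rescaled event of Lemma 4.1 occurs in one of these cycles. By (4.1), $\eta$ then moves a distance at least $ce^{-2\sqrt N}N^{-2}$ in time at most $e^{-N}$. Letting $N\to\infty$ shows that $\eta$ is almost surely not Hölder on $[0,T]$.

The case just treated includes $(\kappa,\rho)=(8,0)$, which is ordinary $\mathrm{SLE}_8$. Now let $\kappa=8$ and let $\rho$ be arbitrary. Let $\sigma$ be the first time that $|X|=\epsilon$, for a fixed $\epsilon>0$. Stop the shifted driving function at time $1$ or when $|X|$ leaves $(\epsilon/2,2\epsilon)$, whichever comes first. By Girsanov's theorem, its law is absolutely continuous with respect to that of a stopped $\mathrm{SLE}_8$ driving function.

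So $\tilde\eta$ is almost surely not Hölder on any initial interval. By (4.1), $\eta$ is not Hölder on $[0,T]$ on the event $\{\sigma<T\}$. The probability of this event tends to $1$ as $\epsilon\to0$. ∎
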